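# Exact Gross-Pitaevskii Equation for Randomly Interacting Cold Bosons up to the Binding Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quenched random pair interactions have been proposed as a description of cold bosons in an amorphous medium, and a replica Hartree-Fock treatment suggests that they renormalise the Gross-Pitaevskii coupling constant. Here the Gross-Pitaevskii equation is proved from the many-body Hamiltonian. The bosons have a hard core and a bounded, stationary random interaction of finite range and either sign. For every disorder strength below the threshold at which clusters of particles bind, and for almost every realisation, the gas condenses completely in the Gross-Pitaevskii limit. The effective coupling is given by a two-particle minimum problem, and the same coupling determines the low-density energy in the thermodynamic limit. Above the threshold the Gross-Pitaevskii description fails. Without disorder this proves a conjecture of Lieb and Yngvason for hard cores with bounded finite-range tails, except at the threshold itself.

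## I. Introduction

Disorder in a Bose gas is usually represented by a random external potential [1,2]. A medium that is heterogeneous on the molecular scale can also make the interaction between the bosons random. On a lattice such interactions support a superglass phase [3]. For the continuum gas van Baardewijk [4] obtained a Gross-Pitaevskii equation with the coupling

$$V_0-\beta\int dx'\,\sigma^2(x,x')\,|\Psi(x')|^2\,\big(\overline{G_d}(x')-G(x')\big),\tag{1}$$

where $V_0$ is the hard-core coupling and $\sigma^2$ the variance of the interaction. That derivation uses replica symmetry and the Hartree-Fock approximation, and it leaves the Green's functions $\overline{G_d}$ and $G$ undetermined.

The rigorous theory of dilute gases does not cover this situation. For non-negative, translation-invariant potentials it provides the leading energy [5,6], the Gross-Pitaevskii limit with complete condensation [7,8], and the Lee-Huang-Yang correction [9,10]. A recent preprint also reports condensation of hard spheres in the thermodynamic limit [11]. A random interaction of zero mean is neither translation invariant nor non-negative.

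The sign is an obstacle even without disorder. Lieb and Yngvason [6] conjectured that the leading energy formula needs only a positive scattering length and the absence of many-body bound states. Lee [12] and Yin [13] proved it when the attractive part is sufficiently shallow or narrow, and Jeblick and Pickl [14] treated the dynamics under similar conditions. The review [15] lists the general case as open.

We remove both restrictions for bosons with a hard core. The Gross-Pitaevskii equation is shown to hold at every interaction strength below the binding threshold, and to fail above it. Its coupling constant is determined exactly.

The proof uses Dyson's idea of trading kinetic energy for a soft potential [5], the cell method of [6], the localisation of kinetic energy of [8], and Yin's separation of isolated pairs from larger clusters [13]. The main new step shows that the larger clusters carry negligible energy, with no smallness condition on the attraction.

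Section II defines the model and section III collects elementary inequalities. The effective coupling is introduced in section IV and an upper bound on the energy is derived in section V. Sections VI and VII prepare the lower bound, which leads to the Gross-Pitaevskii equation in section VIII. Section IX treats the thermodynamic limit, position-dependent disorder and the regime above the threshold. The coupling is evaluated in section X, and section XI concludes.

## II. The model

We set $\hbar=m=1$ and consider $N$ spinless bosons in $\Lambda_L=[0,L]^3$ with Dirichlet boundary conditions. Wave-functions belong to $H^1$ and vanish whenever two particles are closer than the hard-core diameter $a$. The Hamiltonian is

$$H=T+\sum_i L^{-2}U(x_i/L)+s\sum_{i<j}J(x_i,x_j),\qquad T=-\tfrac12\sum_i\nabla_i^2,\tag{2}$$

where $U\ge0$ is bounded and $s\ge0$ is the disorder strength. We write $H[F]$ and $T[F]$ for the quadratic forms, $\langle\cdot\rangle$ for the expectation in a normalised state $F$, and $E_N$ for the ground-state energy.

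The random field $J(x,y)$ is measurable and symmetric, satisfies $|J|\le1$, and vanishes for $|x-y|>b$, where $b>a$. It is stationary and ergodic under the translations $(x,y)\to(x+z,y+z)$. We do not assume independence, isotropy or zero mean, so a non-random $J(x-y)$ is a special case. An overline denotes the disorder average. Reference [4] uses a contact term for the hard core and Gaussian couplings. Section IX B explains why the Gaussian tails must be cut off.

The *binding threshold* $s_c$ is the supremum of those $s$ for which, almost surely, $T+s\sum_{i<j}J\ge0$ for every number of hard-core particles in $\mathbb R^3$. Until section IX B we assume $s<s_c$. Taking a convex combination gives

$$H\ge\theta\,T,\qquad \theta=1-s/s_c>0.\tag{3}$$

Bose symmetry is immaterial in (3) and in upper bounds on $E_N$. Indeed, replacing $F$ by the square root of the permutation average of $|F|^2$ preserves the norm and the potential energy, and does not raise $T$.

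We use the ergodic theorem in the following form [16]. If $\xi(x)$ is a bounded stationary function of the disorder, then almost surely

$$\xi(Lx)\to\overline{\xi}\quad\text{weak-* in }L^\infty\text{ as }L\to\infty.\tag{4}$$

Auxiliary lengths are taken from a countable set, so that one null set suffices.

The Gross-Pitaevskii limit is $L\to\infty$ with $N/L\to\lambda\in(0,\infty)$. For a coupling $V_{\rm eff}\ge0$ let

$$e_{\rm GP}(\lambda)=\min\Big\{\int\tfrac12|\nabla\psi|^2+U\psi^2+\tfrac12V_{\rm eff}\psi^4\ :\ \psi\in H_0^1(\Lambda_1),\ \int\psi^2=\lambda\Big\}.\tag{5}$$

The following facts are standard, see e.g. [7]. The positive minimiser $\psi$ is unique, bounded and continuous. With $\mu$ its Lagrange multiplier, the operator $\mathcal P=-\frac12\nabla^2+U+V_{\rm eff}\psi^2-\mu$ is non-negative and its kernel is spanned by $\psi$. Moreover $e_{\rm GP}=\mu\lambda-\frac12V_{\rm eff}\int\psi^4$.

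Constants $C,c>0$ depend only on $a,b,s,s_c$. In sections VI–VIII and IX A they may also depend on $U$ and $\lambda$.

## III. Hard-core inequalities

Let $B$ be a cube of side $\ell$, and let $u_0$ denote the mean of a function $u$ over its domain. Extension to $\mathbb R^3$, followed by the Hardy and Poincaré inequalities, gives the scale-invariant bound

$$\int_B\frac{|u-u_0|^2}{|x-y|^2}\,dx\le C\int_B|\nabla u|^2,\qquad y\in B.\tag{6}$$

For a function on $B\times B$, apply (6) at fixed $y$. Then apply Poincaré's inequality to the mean over $x$, using $\int_B|x-y|^{-2}dx\le C\ell$. This gives

$$\int_{B\times B}\frac{|u-u_0|^2}{|x-y|^2}\le C\int_{B\times B}|\nabla u|^2.\tag{7}$$

Suppose that $u$ in (6) vanishes for $|x-y|<a$. If $\ell<a/\sqrt3$ it vanishes identically. Otherwise the left side of (6) is at least $ca|u_0|^2$. In both cases Poincaré's inequality yields

$$\int_B|u|^2\le C|B|\int_B|\nabla u|^2.\tag{8}$$

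Now let a cube $Q$ contain $n\ge2$ particles, and let $T_Q$ be their kinetic energy in $Q$, with no boundary condition. Divide $Q$ into $k^3$ equal cubes, with $k=\lfloor(n/2)^{1/3}\rfloor$. At least $n/2$ particles share their small cube with another particle. Applying (8) to each of them gives a form of Dyson's bound [5],

$$T_Q\ge c\,n^2/|Q|.\tag{9}$$

Let $m_D$ be the number of pairs at distance at most $D$. Take $Q$ of side $2D$ and integrate (9) over its translates $Q+z$ with measure $dz/|Q|$. Each such pair is counted with weight at least $1/8$, so

$$\langle m_D\rangle\le CD^3\,T[F].\tag{10}$$

The constant here depends only on $a$. Taking $D=b$ shows that $s_c>0$.

## IV. Two-particle problem

For two particles put $r=|x-y|$, $X=(x+y)/2$ and $\nabla=(\nabla_x,\nabla_y)$. Define the energy density and the hard-sphere scattering solution by

$$\mathcal E(f)=\tfrac12|\nabla f|^2+sJf^2,\qquad f_0=(1-a/r)_+.$$

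For a cube $B$ and a range $R\ge b$, the local coupling is

$$g_R(B)=\frac1{|B|}\min_h\int_{X\in B}\mathcal E(f_0+h)\,dx\,dy.\tag{11}$$

The minimum runs over real $h\in H^1(\mathbb R^6)$ that vanish unless $x,y\in B$ and $a\le r\le R$. We write $g(B)$ when $R$ exceeds the diameter of $B$, so that $g\le g_R$.

Since $f_0$ is harmonic for $r>a$, the integral in (11) equals

$$4\pi a|B|+s\int_{X\in B}Jf_0^2+2s\int Jf_0h+\int\mathcal E(h).\tag{12}$$

By (3), the last term is at least $\frac\theta2\int|\nabla h|^2$. By Hardy's inequality, the term before it is at most $C|B|^{1/2}\|\nabla h\|_2$ in modulus. Hence there is a unique minimiser $h_B$, and

$$\int|\nabla h_B|^2\le C|B|,\qquad |g_R(B)|\le C.\tag{13}$$

Let $B_\ell$ be a cube of side $\ell$. The minimisers of disjoint small cubes can be added to give a competitor for a large cube. Therefore $\overline{g_R(B_{k\ell})}\le\overline{g_R(B_\ell)}$ for integer $k$. The same packing, with $h=0$ in the leftover layer, shows that the following limit exists:

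$$V_{\rm eff}=\lim_{\ell\to\infty}\overline{g(B_\ell)}=\inf_\ell\ \overline{g(B_\ell)}.\tag{14}$$

This is the subadditive construction familiar from stochastic homogenisation [17]. As a function of $s$, $V_{\rm eff}$ is concave and equals $4\pi a$ at $s=0$.

For non-random $J(x-y)$ one has $V_{\rm eff}=4\pi a_{\rm sc}$, where $a_{\rm sc}$ is the scattering length of the full potential. To see this, drop the $X$-gradient in (11), which leaves the variational definition of $4\pi a_{\rm sc}$ as a lower bound. For the opposite bound, take $h$ to be a compactly supported function of $x-y$, cut off near the boundary of $B$.

## V. Trial state

Fix $R\ge b$ and a real $\varphi\in C_c^\infty(\mathbb R^3)$ with $\int\varphi^2=1$, and put $\phi(x)=L^{-3/2}\varphi(x/L)$. Let $N=O(L)$. Let $h$ vanish unless $a\le r\le R$, with $\int|\nabla h|^2=O(L^3)$. Hardy's inequality then gives $\int h^2=O(L^3)$.

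Let $f_R$ equal $f_0$ for $r\le R$, and let $\eta$ vanish there. Both equal one for $r\ge2R$ and are linear in between. We label pairs of particles by $p$ and write $r_p$ and $h_p$ for $r$ and $h$ evaluated on the pair $p$. Let $t$ be the smallest pair distance, and $t_p$ the smallest among the pairs other than $p$. The trial state is

$$\Phi=\Xi\prod_i\phi(x_i),\qquad \Xi=f_R(t)+\sum_ph_p\,\eta(t_p).\tag{15}$$

It vanishes on the hard cores, and the terms of the sum have disjoint supports.

If $m_{2R}=0$, then $\Xi=1$. If $p$ is the only pair within distance $2R$, then $\Xi=f_R(r_p)+h_p$. In every configuration, the quantities $|\Xi^2-1|$, $|\nabla\Xi|^2$ and $|\sum J|\,\Xi^2$ are bounded by a constant times

$$Z=\sum_p\mathbf 1(r_p\le2R)\,\big(1+h_p^2+|\nabla h_p|^2\big).$$

In the probability measure $\prod_i\phi^2(x_i)\,dx_i$, the mean of $Z$ is $O(N^2/L^3)=O(1/L)$. Given the positions of one pair, the probability that some other pair lies within $2R$ is also $O(1/L)$. The configurations with $m_{2R}\ge2$ therefore contribute $O(L^{-2})$, and $\|\Phi\|^2=1+O(1/L)$.

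Integration by parts gives

$$T[\Phi]=\tfrac12\int|\nabla\Xi|^2\prod_j\phi^2(x_j)-\tfrac12\sum_i\int\Xi^2\,(\phi\nabla^2\phi)(x_i)\prod_{j\ne i}\phi^2(x_j).$$

Replacing $\Xi^2$ by one in the last sum and in the external potential costs $O(NL^{-3})=O(L^{-2})$. What remains of the energy is $\binom N2\int\phi^2(x)\phi^2(y)\,\mathcal E(f_R+h)+O(L^{-2})$. Replacing $\phi^2(x)\phi^2(y)$ by $\phi^4(X)$ costs another $O(L^{-2})$. The region $r>R$ contributes at most $C/R$ per unit volume in $X$. Hence

$$H[\Phi]\le\frac N{L^2}\int\big(\tfrac12|\nabla\varphi|^2+U\varphi^2\big)+\frac{N^2}{2L^6}\int\varphi^4(X/L)\,\mathcal E(f_0+h)+\frac{CN^2}{RL^3}\int\varphi^4+O(L^{-2}).\tag{16}$$

The error is uniform in the disorder, and in $h$ subject to the stated bound. We use (16) in two ways.

First take $\varphi$ supported inside $\Lambda_1$. Tile space by cubes $B$ of fixed side $\ell$, take $R\ge2\ell$, and let $h$ be the sum of $h_B$ over the cubes meeting $\Lambda_L$. Averaged over the offset of the tiling, the second integral in (16) is $\int\varphi^4(z/L)\,g(B_\ell+z)\,dz+O(L^2)$. By (4) this equals $L^3\big(\overline{g(B_\ell)}\int\varphi^4+o(1)\big)$, and some offset does at least as well as the average. After $L\to\infty$, let $R\to\infty$, then $\ell\to\infty$, and optimise over $\varphi$. Almost surely,

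$$\limsup LE_N\le e_{\rm GP}(\lambda).\tag{17}$$

Second, we use (16) in infinite space with $U=0$, where $H[\Phi]\ge0$. Given a cube $B$ of side $\ell$, choose the origin so that $B=\Lambda_\ell$. Set $L=\ell$ and $N=\lfloor\lambda\ell\rfloor$, and let $h$ be the minimiser for $g_R(B)$.

For small $\delta>0$, choose $\varphi$ equal to a constant $\varphi_0\in[\frac12,1]$ on $\Lambda_1$, with $\int_{\mathbb R^3\setminus\Lambda_1}\varphi^4\le\delta$. Inequality (16), with range $\max(R,1/\delta)$, gives

$$0\le\lambda^{-1}\int|\nabla\varphi|^2+\varphi_0^4\,g_R(B)+C\delta+O(1/\ell).$$

Take $\delta$ small, then $\lambda$ large, then $\ell$ large. It follows that there is a non-random function $\delta_R(\ell)$ such that, almost surely and for all cubes of side $\ell$,

$$g_R(B)\ge-\delta_R(\ell),\qquad\lim_{\ell\to\infty}\delta_R(\ell)=0.\tag{18}$$

This is a local version of Seiringer's result that the absence of bound states forces a non-negative scattering length [18]. It excludes rare large regions with a net attraction.

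Subadditivity and (18) give $V_{\rm eff}\ge0$ for all $s<s_c$. Concavity in $s$ improves this to

$$V_{\rm eff}\ge4\pi a\,\theta>0.\tag{19}$$

## VI. Three-particle encounters

In sections VI–VIII we take the Gross-Pitaevskii limit and consider normalised bosonic states with

$$H[F]\le E_N+o(1/L).\tag{20}$$

Mixed states are included by letting $F$ take values in an auxiliary Hilbert space. Inequalities for real functions are then applied to each real component. By (3) and (17), $T[F]\le C/L$.

We detect clusters by means of the function

$$S=\sum_{i<j<k}\big(r_{ij}^2+r_{jk}^2+r_{ki}^2\big)^{-2},\qquad r_{ij}=|x_i-x_j|.\tag{21}$$

The bracket is three times the squared distance from the subspace $x_i=x_j=x_k$, which has codimension six. Each term is therefore harmonic away from that subspace, and in particular near the support of $F$. Thus $\nabla^2\log S=-|\nabla\log S|^2$. Multiplying by $|F|^2$, integrating by parts and using the Schwarz inequality gives

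$$\big\langle|\nabla\log S|^2\big\rangle\le8\,T[F].\tag{22}$$

This way of obtaining a Hardy inequality from a positive harmonic function is classical, see [19]. Its use here is that the constant does not depend on $N$.

Next we show that $S$ is typically small. Let $\mathsf M$ be the symmetric matrix with zero diagonal and entries $r_{ij}^{-4/3}$. The inequality between arithmetic and geometric means gives $S\le{\rm Tr}\,\mathsf M^3\le({\rm Tr}\,\mathsf M^2)^{3/2}$. Summing (10) over the scales $D=2^ka\le4L$, we find

$$\langle S^{2/3}\rangle\le2\Big\langle\sum_{i<j}r_{ij}^{-8/3}\Big\rangle\le C\sum_DD^{1/3}\,T[F]\le CL^{-2/3}.\tag{23}$$

Fix $S_0>0$ and $M>0$. Let the angle $\chi$ be $0$ for $S\le S_0e^{-M}$, be $\pi/2$ for $S\ge S_0$, and be linear in $\log S$ in between. Put $F_1=F\sin\chi$ and $F_2=F\cos\chi$. By (22),

$$H[F_1]+H[F_2]=H[F]+\tfrac12\langle|\nabla\chi|^2\rangle\le H[F]+\pi^2M^{-2}\,T[F].$$

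We have $H[F_1]\ge\theta T[F_1]$ and $H[F_2]\ge E_N(1-\|F_1\|^2)$. Therefore

$$\theta\,T[F_1]\le(H[F]-E_N)+E_N\|F_1\|^2+\frac C{M^2L}.\tag{24}$$

By (23), $\|F_1\|\to0$, so the first two terms on the right are $o(1/L)$. On the set $S\ge S_0$ we have $\nabla F_1=\nabla F$ almost everywhere. Since $M$ is arbitrary, for every fixed $S_0>0$,

$$\int_{S\ge S_0}|\nabla F|^2=o(1/L).\tag{25}$$

In particular, the configurations in which some particle has two neighbours within a fixed distance carry kinetic energy $o(1/L)$.

## VII. Soft pair potential

We now replace the interaction by a weak non-negative one. The kinetic energy of both particles of a pair is needed, because the disorder couples their relative and centre-of-mass motion.

Let $B$ have side $\ell$, and let $u\in H^1(B\times B)$ be real and vanish for $r<a$. Write $u_0$ for its mean and $I=\int_{B\times B}|\nabla u|^2$. By (8),

$$|B|\,u_0^2\le|B|^{-1}\int_{B\times B}u^2\le CI.\tag{26}$$

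Take $R$ large, put $K=\log(R/b)$ and $d=KR$, and let $\ell\gg d$. Define the cut-off $\kappa=\kappa_1(r)\kappa_2(x)\kappa_2(y)$. Here $\kappa_1$ is one for $r\le\sqrt{bR}$, zero for $r\ge R$, and linear in $\log r$ in between, while $\kappa_2(x)=\min\{1,{\rm dist}(x,B^c)/d\}$. Then $|\nabla\kappa|\le C/(Kr)$.

The function $v=u_0f_0+\kappa(u-u_0f_0)$ is $u_0$ times a competitor in (11). Hence

$$|B|\,g_R(B)\,u_0^2\le\int_{X\in B}\mathcal E(v).$$

For $u_0=0$ this follows from (3) instead. The gradient of $v$ is

$$\nabla v=\kappa\nabla u+(1-\kappa)u_0\nabla f_0+(u-u_0f_0)\nabla\kappa.$$

On the set $X\in B$, the second term has squared norm at most $Cu_0^2|B|\,(R^{-1/2}+d/\ell)$. In the third term write $u-u_0f_0=(u-u_0)+u_0(1-f_0)$. By (7), its squared norm is at most $CK^{-2}(I+u_0^2|B|)$. With $\delta=K^{-2}+R^{-1/2}+d/\ell$, inequality (26) therefore gives

$$\int_{X\in B}|\nabla v|^2\le(1+C\sqrt\delta)\,I.$$

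For $r\le b$ we have $v=u$ unless $x$ or $y$ lies within distance $d$ of $\partial B$. Let $\Sigma$ be the set of such exceptional pairs in $B\times B$ with $r\le b$. Then

$$\int_{X\in B}Jv^2\le\int_{B\times B}Ju^2+C\int_\Sigma u^2+C\delta I.$$

Finally, Poincaré's inequality gives $|B|^{-1}\int u^2\le|B|u_0^2+CI/\ell$. By (18) and (26), $g_R$ may be replaced by its positive part at a cost $C\delta_R(\ell)I$.

Given $\epsilon\in(0,1)$, we can thus fix $R$ so that, for all sufficiently large $\ell$,

$$\frac{g_R(B)_+}{|B|}\int_{B\times B}u^2\le\int_{B\times B}\big(\mathcal E(u)+\epsilon|\nabla u|^2\big)+C\int_\Sigma u^2.\tag{27}$$

We average over the position of the cube, as in the sliding method of [20]. Put $\tau=V_{\rm eff}/\overline{g_R(B)_+}$, which is at most one by (14), and define

$$w(x,y)=\tau\int\frac{dz}{|B|^2}\ g_R(B+z)_+\,\mathbf 1(x,y\in B+z).\tag{28}$$

This potential vanishes for $r>2\ell$ and satisfies $0\le w\le C\ell^{-3}$, so that $w\le C/(\ell r^2)$. The function $\xi(x)=\int w(x,y)\,dy$ is stationary, bounded by $C$, and has mean $V_{\rm eff}$.

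Apply (27) to $F$ as a function of each pair of coordinates, integrate with $dz/|B|$, and sum over the pairs. A pair with $r\le b$ is counted with weight $1-O(b/\ell)$, and it lies in $\Sigma$ with weight $O(d/\ell)$. Let $\nu_i$ be the number of other particles within distance $2\ell$ of $x_i$. For $W=\sum_{i<j}w(x_i,x_j)$ we obtain

$$\langle W\rangle\le(\tfrac12+\epsilon)\sum_i\int\nu_i|\nabla_iF|^2+s\Big\langle\sum_{i<j}J\Big\rangle+\frac{Cd}\ell\langle m_b\rangle.$$

The hard core bounds $\nu_i$ by a constant depending on $\ell$. By (25), the regions $\nu_i\ge2$ then contribute $o(1/L)$ in total. The last term is controlled by (10). For $\ell\ge d/\epsilon$ and large $L$, we conclude that

$$T[F]+s\Big\langle\sum_{i<j}J\Big\rangle\ge T_{\rm far}+\langle W\rangle-\frac{C\epsilon}L,\qquad T_{\rm far}=\tfrac12\sum_i\int_{\nu_i=0}|\nabla_iF|^2.\tag{29}$$

## VIII. Low-temperature condensate

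Let $\gamma_L$ be the one-particle density matrix of $F$, rescaled to $\Lambda_1$ and normalised to trace one. We have ${\rm Tr}(-\nabla^2\gamma_L)=2L^2T[F]/N\le C$, so the sequence is precompact in trace norm. We pass to any subsequence along which $\gamma_L\to\gamma$.

Consider $T_{\rm far}$ first, in rescaled variables. Let $P$ project, in the variable $x_1$, onto the span of the gradients of the first $k$ Dirichlet eigenfunctions of $\Lambda_1$. For fixed $x_2,\dots,x_N$, the set $\nu_1\ne0$ has volume $O(N\ell^3/L^3)\to0$. The gradients are bounded functions, so $\|P\,\mathbf 1_{\nu_1\ne0}\nabla_1F\|\to0$. Hence

$$\|\mathbf 1_{\nu_1=0}\nabla_1F\|\ge\|P\nabla_1F\|-o(1).$$

Now $\|P\nabla_1F\|^2$ is the contribution of the first $k$ modes to ${\rm Tr}(-\nabla^2\gamma_L)$. Letting $L\to\infty$ and then $k\to\infty$ gives

$$\liminf L\,T_{\rm far}\ge\tfrac12\lambda\,{\rm Tr}(-\nabla^2\gamma).\tag{30}$$

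To estimate $W$, let $Q_z$ be the cube with centre $z$ and volume $|Q|=L^2/\epsilon$. Put

$$v_z=|Q|^{-1}\int_{Q_z\times Q_z}w\le C,\qquad \varrho_z=L^{-2}\psi^2(z/L),$$

with $\psi$ extended by zero. For $u\in H^1(Q_z\times Q_z)$ we have $u^2\ge(1-\epsilon)u_0^2-\epsilon^{-1}(u-u_0)^2$. Using $w\le C/(\ell r^2)$, inequality (7) and Poincaré's inequality, we find

$$\int wu^2\ge(1-\epsilon)\frac{v_z}{|Q|}\int u^2-C\Big(\frac1{\epsilon\ell}+|Q|^{-1/3}\Big)\int|\nabla u|^2.\tag{31}$$

Suppose that $Q_z$ contains $n$ particles, and let $W_Q$ be their mutual interaction. Put $n_*=C_*\epsilon^{-2}$, with $C_*$ a large constant.

If $n>n_*$, then (9) gives $\epsilon T_Q\ge v_z\varrho_zn$, while $W_Q\ge0$.

If $n\le n_*$, we sum (31) over the pairs. Each particle occurs in fewer than $n_*$ pairs. If $\ell$ was chosen large enough in terms of $\epsilon$, the gradient terms add up to at most $\epsilon T_Q$ for large $L$. We then use $n^2/(2|Q|)\ge\varrho_zn-\frac12\varrho_z^2|Q|$.

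In both cases,

$$W_Q+\epsilon T_Q\ge(1-\epsilon)\,v_z\big(\varrho_zn-\tfrac12\varrho_z^2|Q|\big)-Cn/|Q|.$$

Integrate this with $dz/|Q|$. Since $w\ge0$, the expectation of the left side integrates to at most $\langle W\rangle+\epsilon T[F]$. Therefore

$$L\langle W\rangle\ge\frac NL\,{\rm Tr}(Y_L\gamma_L)-\tfrac12\int v_{Lz}\,\psi^4(z)\,dz-C\epsilon,\qquad Y_L(x)=\frac1{|Q|}\int_{Q_{Lx}}v_z\,\psi^2(z/L)\,dz.\tag{32}$$

Up to $O(\ell|Q|^{-1/3})$, $v_z$ is the average of $\xi$ over $Q_z$, a cube of side $o(L)$. By (4), $v_{Lz}\to V_{\rm eff}$ and $Y_L\to V_{\rm eff}\psi^2$ in the weak-* sense. The density of $\gamma_L$ converges in $L^1$, so we may pass to the limit in (32).

Combining (29), (30) and (32) and letting $\epsilon\to0$, we arrive at

$$\liminf L\,H[F]\ge e_{\rm GP}(\lambda)+\lambda\,{\rm Tr}(\mathcal P\gamma).\tag{33}$$

By (17) and (20), the left side is at most $e_{\rm GP}(\lambda)$. Hence ${\rm Tr}(\mathcal P\gamma)=0$, which forces $\gamma=\lambda^{-1}|\psi\rangle\langle\psi|$. This holds for every convergent subsequence.

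Condition (20) also holds for the Gibbs state $\Gamma$ at low temperature. Its entropy $\mathcal S$ satisfies $H[\Gamma]\le E_N+\beta^{-1}\mathcal S$. Comparison with the ideal Bose gas at any inverse temperature $\beta'$ gives $\mathcal S\le\beta'T[\Gamma]+CL^3\beta'^{-3/2}$. With $\beta'=L^{8/5}$ and (3), we get $\mathcal S\le CL^{8/5}(H[\Gamma]+1/L)$. Thus (20) holds whenever $\beta^{-1}=o(L^{-8/5})$.

### A. The condensate equation

We have proved the following.

**Result 1.** *Let $s<s_c$, and let $V_{\rm eff}$ be given by (14). For almost every realisation of $J$, and every sequence $L\to\infty$ with $N/L\to\lambda\in(0,\infty)$,*

$$LE_N\to e_{\rm GP}(\lambda),\qquad{\rm Tr}\,\big|\gamma_L-\lambda^{-1}|\psi\rangle\langle\psi|\big|\to0.\tag{34}$$

*The second limit holds for all states satisfying (20). These include the ground states and the Gibbs states with $\beta^{-1}=o(\rho^{4/5})$, where $\rho=N/L^3$.*

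In the original variables the condensate wave-function is $\Psi(x)=L^{-1}\psi(x/L)$, and it solves

$$\Big[-\tfrac12\nabla^2+L^{-2}\big(U(x/L)-\mu\big)+V_{\rm eff}\,|\Psi(x)|^2\Big]\Psi(x)=0.\tag{35}$$

This equation holds for individual samples, and its coupling is non-random. The temperature range extends far above the chemical potential, which is of order $\rho$.

## IX. Thermodynamic limit

Set $U=0$, and let $e_\pm(\rho)$ be the upper and lower limits of $E_N/L^3$ as $L\to\infty$ with $N/L^3\to\rho$. We divide the system into cubes of side $\ell=(\lambda/\rho)^{1/2}$, with $\lambda$ large and fixed. As $\rho\to0$, each cube is in the Gross-Pitaevskii limit.

Let $E_n(\ell)$ be the ground-state energy of $n$ particles in such a cube. For $n=O(\ell)$, inequality (16) with $h=0$ bounds $\ell E_n(\ell)$ uniformly in the disorder. So the first limit in (34) also holds on average. From (5), $e_{\rm GP}(\lambda)\ge\frac12V_{\rm eff}\lambda^2$, and the ratio of the two sides tends to one as $\lambda\to\infty$.

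For the upper bound, separate the cubes by corridors of width $b$. Fill them with $n=\lfloor\rho(\ell+b)^3\rfloor+1$ particles each until all $N$ particles are placed. The energies are non-negative, and a single partly filled cube is negligible. Averaging over the offset of the lattice and using (4), we find almost surely

$$e_+(\rho)\le\ell^{-3}\,\overline{E_n(\ell)}=\rho^2\big(\lambda^{-2}e_{\rm GP}(\lambda)+o(1)\big)\qquad(\rho\to0).\tag{36}$$

For the lower bound, take functions $\zeta_\alpha$ that are translates of one another on a lattice of spacing $(1-\delta)\ell$. Each is supported in a cube of side $\ell$ and equals one on the concentric cube of side $(1-2\delta)\ell$. They can be chosen with $\sum\zeta_\alpha^2=1$ and $\sum|\nabla\zeta_\alpha|^2\le C(\delta\ell)^{-2}$.

For a list of labels $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_N)$ put $F_{\boldsymbol\alpha}=F\prod_i\zeta_{\alpha_i}(x_i)$. Then

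$$\sum_{\boldsymbol\alpha}T[F_{\boldsymbol\alpha}]=T[F]+\tfrac12\Big\langle\sum_{i,\alpha}|\nabla\zeta_\alpha(x_i)|^2\Big\rangle.$$

Let $H_{\boldsymbol\alpha}$ be $H$ without the terms $J$ between particles with different labels, and let Av denote the average over the offset of the lattice. If $\delta\ell\ge b$, two particles within distance $b$ receive different labels with average weight at most $C\delta$. By (10), for normalised $F$,

$${\rm Av}\sum_{\boldsymbol\alpha}H_{\boldsymbol\alpha}[F_{\boldsymbol\alpha}]\le H[F]+C\delta\,T[F]+CN(\delta\ell)^{-2}.\tag{37}$$

The operator $H_{\boldsymbol\alpha}$ is a sum over independent cubes. For each cube define

$$\Omega_\ell=\ell\,\min_n\big(E_n(\ell)-V_{\rm eff}\,\rho\,n\big).$$

By (3) and (9), the minimum is attained at some $n\le C\lambda\ell$, so $-C\lambda^2\le\Omega_\ell\le0$. Suppose that the minimising $n/\ell$ tends to $\lambda'$ along a sequence $\ell\to\infty$. By Result 1, or by $E_n\ge0$ if $\lambda'=0$,

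$$\liminf\Omega_\ell\ge V_{\rm eff}\big(\tfrac12\lambda'^2-\lambda\lambda'\big)\ge-\tfrac12V_{\rm eff}\lambda^2.$$

By Fatou's lemma the last bound also holds for $\overline{\Omega_\ell}$.

Apply (37) to the ground state, and use (3) and (4). Almost surely,

$$(1+C\delta)\,e_-(\rho)\ge V_{\rm eff}\rho^2+\frac{\overline{\Omega_\ell}}{(1-\delta)^3\ell^4}-\frac{C\rho}{(\delta\ell)^2}\ge\rho^2\Big(V_{\rm eff}-\frac{V_{\rm eff}}{2(1-\delta)^3}-\frac C{\delta^2\lambda}-o(1)\Big).$$

We now let $\lambda\to\infty$ and then $\delta\to0$, here and in (36).

**Result 2.** *Let $s<s_c$. For each small $\rho$, almost surely,*

$$e_\pm(\rho)=\tfrac12V_{\rm eff}\,\rho^2\,\big(1+o(1)\big),\tag{38}$$

*where the error is bounded by a non-random function that vanishes as $\rho\to0$.*

Without disorder this reads $e_\pm=2\pi a_{\rm sc}\rho^2(1+o(1))$. This is the formula conjectured in [6], for a hard core with any bounded finite-range tail strictly below the binding threshold.

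### A. Position-dependent disorder

Let the pair $(x_i,x_j)$ in (2) have strength $s\big((x_i+x_j)/2L\big)$, where $s(\cdot)$ is continuous with values in $[0,s_1]$ and $s_1<s_c$. The proof of Result 1 needs two changes.

First, (3) must be replaced. Apply (37) with $\ell=\delta L$ and freeze $s$ in each cube. By (10), freezing costs a multiple of $T[F]$ that vanishes with $\delta$. Inequality (3) holds in each cube, and $\sum T[F_{\boldsymbol\alpha}]\ge T[F]$. For small fixed $\delta$ it follows that

$$H\ge\tfrac12(1-s_1/s_c)\,T-O(1/L).$$

This still gives $T[F]=O(1/L)$ and the entropy estimate. In (24) it adds only a term $O(1/L)\|F_1\|^2$.

Second, in sections V and VII we freeze $s$ at the centre of each cube $B$, at a cost $o(1/L)$. By (12) and (13), $g_R(B;s)$ is uniformly Lipschitz in $s\in[0,s_1]$. By concavity, (18) is uniform in $s$. Approximating $s(\cdot)$ by step functions then extends (4) to $g(B+Lx;s(x))$, and to the potential (28) with $\tau$ evaluated at the local strength. The limiting couplings in the upper and lower bounds are both $V_{\rm eff}(s(x))$.

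Result 1 therefore holds with the position-dependent coupling $V_{\rm eff}\big(s(x/L)\big)$ in (35).

### B. Above the threshold

Let $s>s_c$. With positive probability, some finite number of particles has a state of negative energy. A countable family of compactly supported states is dense. Hence there are a fixed $n$, a fixed normalised $n$-particle state $F$ of compact support, and a number $e_0>0$ such that $T[F]+s\langle\sum J\rangle\le-e_0$ with positive probability.

By (4), a large box almost surely contains at least $c_0L^3$ well-separated translates of $F$ with this property, for some $c_0>0$. Filling $\lfloor N/n\rfloor$ of them and isolating the remaining particles gives

$$\limsup E_N/N\le-e_0/n<0.\tag{39}$$

This holds in the Gross-Pitaevskii limit and at every sufficiently small density. Both energy formulas, (34) and (38), therefore fail for $s>s_c$, and the threshold is sharp.

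The same argument applies to a centred, locally bounded, stationary ergodic Gaussian field $J$ of finite range with continuous covariance. Suppose its variance is non-zero somewhere outside the core. Then $\int Ju^2$ is a non-degenerate Gaussian variable for a suitable two-particle state $u$, so $T[u]+s\int Ju^2<0$ with positive probability for every $s>0$. Untruncated Gaussian couplings thus have $s_c=0$.

## X. Two-particle Green's function

We return to $s<s_c$ and take $\overline J=0$, as in [4]. Let $\mathcal T_B$ be the operator $-\frac12\nabla^2$ on $\{x,y\in B,\ r>a\}$ with Dirichlet conditions. Minimising (12) gives

$$V_{\rm eff}=4\pi a-s^2\lim_{|B|\to\infty}\frac1{|B|}\ \overline{\big(Jf_0,\,(\mathcal T_B+sJ)^{-1}Jf_0\big)}.\tag{40}$$

Let $s_c'>0$ be the binding threshold of the field $-J$. Inequality (3) for two particles, applied to $J$ and to $-J$, gives

$$(1-s/s_c)\,\mathcal T_B\le\mathcal T_B+sJ\le(1+s/s_c')\,\mathcal T_B.$$

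It remains to evaluate (40) with $\mathcal T_B^{-1}$ in place of the full resolvent.

Write $q=(x,y)$, and let $G(q,q')$ be the Dirichlet Green's function of $-\frac12\nabla^2$ in $\{r>a\}\subset\mathbb R^6$. As $B$ grows, the kernel of $\mathcal T_B^{-1}$ increases to $G\le C|q-q'|^{-4}$. This bound is integrable in $q'$ over the region $r'\le b$. By stationarity and dominated convergence, $|B|^{-1}\overline{(Jf_0,\mathcal T_B^{-1}Jf_0)}$ tends to

$$A=\int_{X=0}d^3(x-y)\int d^6q'\ f_0(q)\,G(q,q')\,f_0(q')\ \overline{J(q)J(q')}.\tag{41}$$

The packing argument of section IV shows that this limit is also the supremum over $B$. Hence $A>0$ unless $J$ vanishes outside the core.

**Result 3.** *If $\overline J=0$, then for all $s<s_c$,*

$$4\pi a-\frac{s^2A}{1-s/s_c}\ \le\ V_{\rm eff}\ \le\ 4\pi a-\frac{s^2A}{1+s/s_c'}.\tag{42}$$

In particular $V_{\rm eff}=4\pi a-s^2A+O(s^3)$. Disorder of zero mean strictly lowers the coupling, and by (19) it cannot lower it to zero before clusters bind.

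As an example, let $J=j(r)\,\xi(X)$, where $\xi$ has zero mean and $\overline{\xi(X)\xi(0)}=\int e^{ik\cdot X}\nu(dk)$. A Fourier transform in $X$ reduces the kinetic energy to the radial operator $-d^2/dr^2+k^2/4$ on $r>a$. Inserting its Green's function gives

$$A=16\pi\int\nu(dk)\int_a^bdr\int_a^rdr'\ (r-a)j(r)\,(r'-a)j(r')\ \frac{\sinh\big(|k|(r'-a)/2\big)}{|k|}\,e^{-|k|(r-a)/2}.\tag{43}$$

The renormalisation thus depends on the spatial correlations of the disorder as well as on its variance.

## XI. Conclusions

The Gross-Pitaevskii equation has been proved for hard-core bosons with a quenched random interaction of either sign. Below the binding threshold almost every sample condenses completely in the Gross-Pitaevskii limit, with the non-random coupling (14). The same coupling gives the leading energy in the thermodynamic limit. Above the threshold the energy per particle stays below a negative constant as the density vanishes.

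The exact coupling differs in form from the Hartree-Fock expression (1), where the correction carries a factor of the condensate density and depends on temperature. In the dilute limit the leading correction is a two-particle effect. It is independent of the density and, in the range covered here, of the temperature. It depends on position only when the statistics of the medium do.

For non-random potentials with a hard core, the smallness conditions of [12,13] are replaced by $s<s_c$. Those works also allow soft cores and give rates of convergence, which the present argument does not. We make no claim about the point $s=s_c$, temperatures comparable to the critical one, condensation in the thermodynamic limit, or the infinite-range version of the model in [4].
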